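\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\title[Mostow rigidity for $\mathrm{II}_1$ factors]{Mostow rigidity for the $\mathrm{II}_1$ factors\\ of real hyperbolic lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{cora}{Corollary}
\renewcommand{\thecora}{\Alph{cora}}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\M}{{\mathbb M}}
\newcommand{\B}{{\mathbb B}}
\newcommand{\Hy}{{\mathbb H}}
\newcommand{\BB}{{\mathcal B}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\hh}{{\mathcal H}}
\newcommand{\hk}{{\mathcal K}}
\newcommand{\hl}{{\mathcal L}}
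\newcommand{\hv}{{\mathcal V}}
\newcommand{\G}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\varphi}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\vt}{\mathbin{\bar{\otimes}}}
\newcommand{\ip}[1]{\langle#1\rangle}
\newcommand{\HH}{$(\mathrm{HH})$}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\re}{Re}
\begin{document}
\begin{abstract}
We prove that two orientable real hyperbolic manifolds of finite volume and
of dimension at least four are isometric as soon as their fundamental groups
have stably isomorphic von Neumann algebras. Moreover, up to unitary conjugacy,
every such isomorphism comes from an isometry and a character.
\end{abstract}
\maketitle

\section{Introduction}
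By Connes' classification of injective factors (\cite{connes:cls}), the
$\mathrm{II}_1$ factor $L(\G)$ retains no information about an amenable ICC
group $\G$. Lattices in simple Lie groups are expected to behave in the opposite
way. The theorem of Mostow and Prasad (\cite{mostow,prasad}) recovers a
finite-volume hyperbolic manifold of dimension at least three from its
fundamental group $\G$. Can it be recovered from $L(\G)$?

Groups which are remembered by their factors were first constructed in
\cite{ipv}, and with property (T) in \cite{cios}. Property (T) alone is not
sufficient (\cite{oai0,zhou}). For lattices with property (T), a complete
rigidity theorem is given in the recent preprints \cite{oai1,oai2}. It covers
the quaternionic and Cayley hyperbolic spaces, but not the real ones, which are
the subject of Mostow's original theorem. Lattices in $\SO(n,1)$ have the Haagerup
property and the complete metric approximation property. Ozawa and Popa
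(\cite{op2}) combined these in the property \HH$^+$, and deduced that $L(\G)$
has no Cartan subalgebra and that the profinite crossed products have only one.
Strong solidity of $L(\G)$, and uniqueness of the Cartan subalgebra for arbitrary
free ergodic probability-measure-preserving actions, followed in \cite{sinclair}
and \cite{pv}. All these properties are shared by the free groups, and we know of
no earlier result which recovers a real hyperbolic lattice from its factor.
In this paper, we prove such a result in every dimension $n\geq4$.

\begin{thmA}\label{thm:A}
Let $\G\subset\SO^\circ(m,1)$ and $\La\subset\SO^\circ(n,1)$ be torsion-free
lattices, with $m,n\geq4$, and let $\theta\colon L(\La)\to L(\G)^t$ be a
$*$-isomorphism for some $t>0$. Then, $m=n$ and $t=1$. Moreover, there are
$h\in\Isom(\Hy^n)$ with $h\La h^{-1}=\G$, a character $\chi$ of $\La$ and a
unitary element $w\in L(\G)$ such that
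\[
\forall s\in\La,\quad \theta(v_s)=\chi(s)\,wu_{hsh^{-1}}w^*.
\]
\end{thmA}

Here $u_g$ and $v_s$ are the canonical unitary elements. The lattices need not be
cocompact or arithmetic.

\begin{cora}\label{cor:A}
Let $X$ and $Y$ be orientable real hyperbolic manifolds of finite volume and of
dimension at least four. Then, $L(\pi_1X)$ and $L(\pi_1Y)$ are stably isomorphic
if and only if $X$ and $Y$ are isometric. The fundamental group of the factor
$L(\pi_1X)$ is trivial, and
\[
\Out(L(\pi_1X))\cong\Hom(\pi_1X,{\mathbb T})\rtimes\Isom(X).
\]
\end{cora}

As in Mostow's proof, there are two steps. The first is a regularity statement at
infinity. Let $\BB(\G)=L^\infty(S)\rtimes\G$ be the crossed product for the action
on the boundary sphere $S$ with its Lebesgue measure. Writing
$L(\G)^t=p(\M_k\otimes L(\G))p$, we say that $\theta$ is \emph{absolutely
continuous} if it extends to a $*$-isomorphism from $\BB(\La)$ onto
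$p(\M_k\otimes\BB(\G))p$.

\begin{thmA}\label{thm:B}
Under the assumptions of Theorem \ref{thm:A}, one has $m=n$ and $\theta$ is
absolutely continuous.
\end{thmA}

The second step is a noncommutative form of the principle that an absolutely
continuous boundary map is a M\"obius transformation (cf.\ \cite{sullivan2}).
It holds for surfaces as well.

\begin{thmA}\label{thm:C}
Let $\G,\La\subset\SO^\circ(n,1)$ be torsion-free lattices, with $n\geq2$.
Then, every absolutely continuous $*$-isomorphism
$\theta\colon L(\La)\to L(\G)^t$ satisfies the conclusion of Theorem \ref{thm:A}.
\end{thmA}

We impose no decay condition on the Fourier coefficients of $\theta(v_s)$, and
this is the main difficulty in Theorem \ref{thm:B}. (Compare the integrability
assumption in the measure equivalence theorem of \cite{bfs}.) We use the
Gaussian form (\cite{ps,sinclair}) of the deformation considered in \cite{op2}.
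The deformation coming from $\G$ yields a harmonic cocycle of $\La$ in an
ultraproduct. We show that the part of the ultraproduct where heavy tails can
appear carries no cohomology. The idea of playing cohomology against the decay of
matrix coefficients is Shalom's (\cite{shalom1}), who applied it to group
homomorphisms. For Theorem \ref{thm:C}, we continue the Knapp--Stein
operators analytically to a point where they have finite rank. This gives a
Lorentz matrix with operator entries, and we prove that the entries commute.
This last step is in the spirit of Goswami's theorem that connected manifolds have
no quantum symmetry (\cite{goswami}).

Two questions are left open. We do not treat dimension three, where
Proposition \ref{prop:coh} below fails. Nor do we prove W$^*$-superrigidity, in
which $\La$ would be an arbitrary countable group.

\section{Lattices in $\SO(n,1)$}\label{sec:lattice}
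Let $G=\SO^\circ(n,1)$, $K=\SO(n)$ and $d=n-1$. We use the ball model of $\Hy^n$,
with origin $o$ and boundary $S\subset\R^n$, and denote by $dy$ the uniform
probability measure on $S$. For $g\in G$, let $|g|=\mathrm{dist}(o,go)$ and let
$g'(y)$ be the conformal factor of $g$ at $y\in S$. Put $\iota_0=1$ and
$\iota_1=\dots=\iota_n=-1$. We equip $\R^{n+1}$ with the form
$[a,a']=\sum_i\iota_ia_ia_i'$ and write $\hat y=(1,y)$. Then,
\begin{equation}\label{eq:cone}
[\hat y,\hat z]=\tfrac12|y-z|^2,\quad \widehat{gy}=g'(y)\,g\hat y,\quad
|gy-gz|^2=g'(y)g'(z)|y-z|^2.
\end{equation}
Inner products are linear in the first variable, and $C,c>0$ denote constants
which may change from line to line.

From now on, all lattices are torsion-free. We recall some standard facts about a
lattice $\G\subset G$. It is finitely generated and ICC. The centralizer of a
non-trivial element is virtually abelian and has a fundamental domain in a conull
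subset of $S$. The action $\G\curvearrowright S$ is topologically amenable, so
that its full and reduced crossed products coincide and are nuclear (\cite{bo}).
The group $\G$ has the complete metric approximation property (\cite{dch}).
Finally, $|\{g\in\G:|g|\le r\}|\le Ce^{dr}$, and the probability measures
proportional to $\sum_{g\in\G}e^{-(d+\e)|g|}\delta_{go}$ converge on the closed
ball to $dy$ as $\e\to0$ (\cite{sullivan1}).

For $w\in\C$, define $\sigma_w(g^{-1})f=(g')^{d/2+w}\,f\circ g$ on $L^2(S)$. For
$w\in i\R$, this is the spherical principal series, which is unitary and
irreducible. For $\re w\geq0$, let $I_w$ be the contraction on $L^2(S)$ which
acts on the spherical harmonics of degree $l$ as the scalar
\[
\mu_l(w)=\prod_{j=0}^{l-1}\frac{d/2-w+j}{d/2+w+j}.
\]
These are the normalized Knapp--Stein operators (\cite{ks}). They are strongly
continuous in $w$, holomorphic for $\re w>0$, and unitary for $w\in i\R$. By the
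Funk--Hecke formula, $I_w$ has the kernel
$|y-z|^{2w-d}/\int|y-z|^{2w-d}dz$ for real $w>0$. One has
$I_w\sigma_w(g)=\sigma_{-w}(g)I_w$. In particular,
\begin{equation}\label{eq:kernels}
I_{d/2}\mbox{ has the kernel }1,\quad I_{d/2+1}\mbox{ has the kernel }[\hat y,\hat z].
\end{equation}

Let $\hv$ be the completion of the smooth measures of total mass zero on $S$ for
the logarithmic energy $\|\nu\|^2=-\iint\log|y-z|\,d\nu(y)\,d\bar\nu(z)$. By
differentiating $I_w$ at $w=d/2$, one sees that this form has the eigenvalue
$\frac{(l-1)!\,(d-1)!}{2(d+l-1)!}\sim c\,l^{-d}$ in degree $l\geq1$. Thus $\hv$ is
a hyperplane of the Sobolev space $H^{-d/2}(S)$, and its inner product is a compact
perturbation of a multiple of the usual one. By \eqref{eq:cone}, the push-forward
of measures is a unitary representation $\pi$ of $G$ on $\hv$. It preserves real
measures, and has the real $1$-cocycle $b(g)=g_*dy-dy$.

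\begin{lem}\label{lem:cocycle}
Let $n\geq3$. The following are true.
\begin{enumerate}
\item For every spherical harmonic $\xi\in\hv$, one has
$|\ip{\pi(g)\xi,\xi}|\le C_\xi e^{-|g|}$.
\item The cocycle $b$ is proper.
\item There is a unital $*$-homomorphism from $C(S)$ into the Calkin algebra of
$\hv$ which is covariant with respect to $\pi$.
\end{enumerate}
\end{lem}
\begin{proof}
One has $g'(y)\le Ce^{-|g|}|y-g^-|^{-2}$ for some $g^-\in S$. Since $d\geq2$, it
follows from \eqref{eq:cone} that
\[
\iint|gy-gz|\,dy\,dz\le2\Bigl(\int g'(y)^{1/2}dy\Bigr)^2\le Ce^{-|g|}.
\]
The coefficient in (1) equals $\iint(f(gy)-f(gz))\xi(y)\,dy\,dz$ for a smooth
function $f$ depending only on $\xi$. This proves (1). Since the potential of $dy$
is constant, Jensen's inequality gives
$\|b(g)\|^2\geq-\iint\log|gy-gz|\,dy\,dz-C\geq|g|-C$. This proves (2).
Multiplication by $f\in C^\infty(S)$ is bounded on $H^{-d/2}(S)$, and is covariant.
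Its adjoint is multiplication by $\bar f$ modulo compact operators, because the
commutator of $f$ with a pseudodifferential operator has lower order. The
resulting $*$-homomorphism into the Calkin algebra extends to $C(S)$, since
strictly positive smooth functions have smooth square roots.
\end{proof}

For the rest of this section, $\La\subset G$ is a lattice and $n\geq4$, so that
$d\geq3$.

\begin{defn}
A function $f$ on $\La$ is \emph{small} if $\sum_se^{-\alpha|s|}|f(s)|<\infty$ for
some $\alpha<d-1$. A unitary representation $\rho$ of $\La$ is \emph{small} if all
its coefficients $s\mapsto\ip{\rho(s)\xi,\xi}$ are small.
\end{defn}

Sums and geometric means of two small functions are small. The next lemma is a
variant of the argument of \cite{chh}.

\begin{lem}\label{lem:small}
Let $q<d$, and suppose that $\rho$ has a total set of vectors whose coefficients
belong to $\ell^q(\La)$. Then, every representation weakly contained in $\rho$ is
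small. In particular, this applies to the regular representation $\lambda$.
\end{lem}
\begin{proof}
We may assume $q>2$. Choose $\beta$ with $d/2-d/q<\beta<d/2-1$. The function
$e^{-\beta|s|}$ is positive definite (\cite{fh}); let $\rho_\beta$ be its GNS
representation. By H\"older's inequality, $\rho\otimes\rho_\beta$ has a total set
of vectors with coefficients in $\ell^2(\La)$. Hence $\rho'\otimes\rho_\beta$ is
weakly contained in $\lambda$ whenever $\rho'$ is weakly contained in $\rho$.
Therefore,
\[
\sum_se^{-(\alpha+\beta)|s|}|\ip{\rho'(s)\xi,\xi}|
\le\|\lambda(e^{-\alpha|\cdot|})\|\,\|\xi\|^2.
\]
The right hand side is finite for every $\alpha>d/2$, by discreteness and
Harish-Chandra's estimate $\ip{\sigma_0(g)1,1}\le C(1+|g|)e^{-d|g|/2}$. It remains
to choose $\alpha$ so that $\alpha+\beta<d-1$.
\end{proof}

We denote by $\bar H^1$ the reduced first cohomology. For a generating symmetric
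probability measure $\mu$, which is finitely supported on $\La$ or smooth and
compactly supported on $G$, it is identified with the space of
\emph{$\mu$-harmonic} cocycles, i.e., those satisfying $\int c\,d\mu=0$ (see
\cite{eo}).

\begin{prop}\label{prop:coh}
Suppose that $\bar H^1(\La,\rho)\neq0$. Then, every total set of vectors contains
a vector $\xi$ such that
\[
\liminf_{\e\to0^+}\ \e\sum_{s\in\La}e^{-(d-1+\e)|s|}|\ip{\rho(s)\xi,\xi}|>0.
\]
In particular, $\rho$ is not small.
\end{prop}
\begin{proof}
Let $\tilde\rho$ be the induced representation, given by right translation on the
functions $\eta$ on $G$ such that $\eta(sg)=\rho(s)\eta(g)$. We first check that
$\bar H^1(G,\tilde\rho)\neq0$. Let $c$ be a cocycle for $\rho$. Since $n\geq4$, the
lattice $\La$ is square-integrable (\cite{shalom1}, see also \cite{bfs}). Thus there
is a function $F$ on $G$ with $F(sg)=c(s)+\rho(s)F(g)$ for which
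$h\mapsto F(\,\cdot\,h)-F$ is a cocycle for $\tilde\rho$. If the latter is a limit
of coboundaries, there are functions $F_j$ with the same equivariance such that
$\int_{\La\backslash G}\|F_j(gh)-F_j(g)\|^2dg\to0$ locally uniformly in $h$. The
means $\xi_j$ of $F_j$ over a fixed small open set then satisfy
$c(s)+\rho(s)\xi_j-\xi_j\to0$ for all $s$. So $c$ is a limit of coboundaries too.

Take $\mu$ on $G$ to be bi-$K$-invariant, and a non-zero $\mu$-harmonic cocycle
$\tilde c$. Since $\tilde c(g)=\int\tilde c(gh)\,d\mu(h)$, it is smooth and vanishes
on $K$. Put $F(go)=\tilde c(g)$. One has $(\Delta F)(go)=\tilde\rho(g)\zeta$ for a
vector $\zeta$ which is fixed by $\tilde\rho(\mu)$, and hence by $G$. The
homomorphism $\ip{\tilde c(\cdot),\zeta}$ vanishes, so $\zeta=0$ and $F$ is harmonic
on $\Hy^n$. By equivariance, $dF_o\neq0$.

The vectors $\eta(g)=\sum_sf(s^{-1}g)\rho(s)\xi$, where $f\in C_c(G)$ and $\xi$
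belongs to the given set, are total. Choose one such that $\ip{dF_o,\eta}\neq0$.
Let $\Psi(|g|)$ be the average of $|\ip{\tilde\rho(\cdot)\eta,\eta}|$ over $KgK$.
By integration in polar coordinates, one has for $0<\e<1$ that
\begin{equation}\label{eq:polar}
\int_0^\infty e^{(1-\e)r}\Psi(r)\,dr
\le C\sum_se^{-(d-1+\e)|s|}|\ip{\rho(s)\xi,\xi}|.
\end{equation}
Let $P=n\int_K\Tr(k)\tilde\rho(k)\,dk$ be the isotypic projection for the standard
representation of $K$. It fixes the range of $dF_o$. Hence $u=\ip{F,P\eta}$ is a
non-zero harmonic function of the form $\phi(r)\,(a\cdot y)$ in polar coordinates,
where $a\in\C^n$ and $\phi'(0)=1$. The equation
$(\phi'\sinh^dr)'=d\,\phi\sinh^{d-2}r$ shows that $\phi$ is increasing. So, for
every $R\geq1$, there is $g$ with $|g|=R$ such that the tangential derivative of
$u$ at $go$ has norm at least $ce^{-R}$. On the other hand,
$du_{go}(gE)=\ip{dF_o(E),P\tilde\rho(g)^{-1}P\eta}$ for every tangent vector $E$ at
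$o$. It follows that
\[
ce^{-2R}\le\|P\tilde\rho(g)^{-1}P\eta\|^2\le C\int_K\Psi(|gkg^{-1}|)\,dk
\le C\int_0^{2R}e^{d(r/2-R)}\Psi(r)\,dr.
\]
For the last inequality, note that $r=|gkg^{-1}|$ satisfies
$\sinh(r/2)=\sinh R\,\sin(\vartheta/2)$, where the angle $\vartheta$ has density
proportional to $\sin^{d-1}\vartheta$. Multiply by $e^{(2-2\e)R}$ and integrate
over $R\geq1$. Since $d>2$, this yields
$c/\e\le C\int_0^\infty e^{(1-\e)r}\Psi(r)\,dr$, and we are done by
\eqref{eq:polar}.
\end{proof}

\section{Miscellaneous Results}\label{sec:misc}
We collect three lemmas. The first rests on the theorem of Cowling and Steger
(\cite{cs}) that an irreducible unitary representation of $G$ which is not in the
discrete series stays irreducible on every lattice.

\begin{lem}\label{lem:irred}
Let $\G\subset G$ be a lattice and $w\in i\R$. Then, every
$T\in\B(L^2(S))\vt L(\G)$ which commutes with $\sigma_w(g)\otimes u_g$ for all
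$g\in\G$ is a scalar.
\end{lem}
\begin{proof}
Write $T=\sum_gT_g\otimes u_g$, so that
$T_{hgh^{-1}}=\sigma_w(h)T_g\sigma_w(h)^*$. Then $T_1$ is a scalar. The operator
$f\mapsto\sum_{g\neq1}T_gf\otimes\delta_g$ intertwines $\sigma_w|_\G$ with a
representation on $L^2(S\times(\G\setminus\{1\}))$, where $\G$ acts on the second
coordinate by conjugation. This action has a fundamental domain, since
centralizers have one in $S$. So the latter representation is a multiple of the
regular one, and has no irreducible subrepresentation because $L(\G)$ is of type
$\mathrm{II}_1$. Hence $T_g=0$ for $g\neq1$.
\end{proof}

\begin{lem}\label{lem:cs}
Let $(N,\Tr)$ be a semifinite von Neumann algebra, $x,y\in N$ and
$\eta\in L^2(N)$. Then,
\[
|\ip{x\eta y^*,\eta}|^2\le\ip{x|\eta^*|x^*,|\eta^*|}\,\ip{y|\eta|y^*,|\eta|}.
\]
\end{lem}
\begin{proof}
Write $\eta=|\eta^*|^{1/2}v|\eta|^{1/2}$ with $v$ a partial isometry. Then,
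$\ip{x\eta y^*,\eta}=\Tr(v^*x_0vy_0)$ for $x_0=|\eta^*|^{1/2}x|\eta^*|^{1/2}$ and
$y_0=|\eta|^{1/2}y^*|\eta|^{1/2}$. Apply the Cauchy--Schwarz inequality.
\end{proof}

The last lemma says that an operator-valued isometry of the light cone is linear.
The operators are unbounded, and the point is to find a common domain. Let $\hl$ be
a separable Hilbert space, and equip $\hl^{n+1}$ with the form
$[\zeta,\zeta']=\sum_i\iota_i\ip{\zeta_i,\zeta_i'}$. Suppose that for every
$z\in S$ we are given, measurably, strongly commuting self-adjoint operators
$Z_0(z),y_1(z),\dots,y_n(z)$ on $\hl$, where $Z_0(z)$ is positive and injective
and $\sum_iy_i(z)^2=1$. Put $Z_i(z)=y_i(z)Z_0(z)$ and
$Z(z)=(Z_i(z))_{i=0}^n\colon\dom Z_0(z)\to\hl^{n+1}$.

\begin{lem}\label{lem:linear}
Suppose that there is $\kappa>0$ such that, for a.e.\ $(z,z')$,
\begin{equation}\label{eq:twopoint}
[Z(z)\xi,Z(z')\xi']=\kappa[\hat z,\hat z']\ip{\xi,\xi'}\quad
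(\xi\in\dom Z_0(z),\ \xi'\in\dom Z_0(z')).
\end{equation}
Let $\D$ be the space of vectors which belong to $\dom Z_0(z)$ for a.e.\ $z$.
Then, $\D$ is dense and there are symmetric operators $Q_{ij}$ on $\D$ such that
$Z_i(z)|_\D=\sum_jQ_{ij}\hat z_j$ for a.e.\ $z$, and
\begin{equation}\label{eq:lorentz}
\sum_i\iota_i\ip{Q_{ij}\xi,Q_{il}\eta}=\kappa\,\iota_j\delta_{jl}\ip{\xi,\eta}
\quad(\xi,\eta\in\D).
\end{equation}
Moreover, some real linear combination $T$ of the $Q_{ij}$ is self-adjoint on $\D$
with bounded inverse, and all $Q_{ij}T^{-1}$ are bounded.
\end{lem}
\begin{proof}
Call $(z,z')$ \emph{good} if \eqref{eq:twopoint} holds. Every pair $(z,z)$ is good.
Let $(z_1,z_2)$ be a good pair of distinct points, and put $A_j=Z_0(z_j)$,
$D_j=A_j^{-1}$ and $\gamma=\kappa[\hat z_1,\hat z_2]>0$.

We claim that $T=A_1+A_2$ is self-adjoint on $\D_0=\dom A_1\cap\dom A_2$. The
argument follows Okazawa (\cite{okazawa}). The bounded operator
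$L=1-\sum_iy_i(z_2)y_i(z_1)$ has the real part
$\frac12\sum_i(y_i(z_1)-y_i(z_2))^2\geq0$. By \eqref{eq:twopoint}, one has
$\dom A_1\subset\dom D_2$ and $D_2\xi=\gamma^{-1}LA_1\xi$ for $\xi\in\dom A_1$.
Thus, for $\e>0$, the operator $E=\gamma^{-1}L+\e D_1$ equals $(D_2+\e)D_1$ on
$\dom D_1$. Let $B_\e=(D_2+\e)^{-1}$ and $\xi\in\dom A_1$. Then,
$\ip{E\zeta,B_\e A_1\xi}=\ip{\zeta,\xi}$ for all $\zeta\in\dom D_1$, i.e.,
$E^*B_\e A_1\xi=\xi$. Since $E^*=\gamma^{-1}L^*+\e D_1$ is accretive, one obtains
$\re\ip{B_\e\xi,A_1\xi}\geq0$. It follows that
\[
\|A_1\xi\|^2+\|B_\e\xi\|^2+\|\xi\|^2\le\|(A_1+B_\e+1)\xi\|^2.
\]
Given $\zeta\in\hl$, solve $(A_1+B_\e+1)\xi_\e=\zeta$. By this inequality, a weak
limit point $\xi$ of $\xi_\e$ as $\e\to0$ belongs to $\D_0$ and satisfies
$(T+1)\xi=\zeta$. Since $T$ is positive and symmetric, the claim follows.

Let $\mathbf T=Z(z_1)+Z(z_2)\colon\D_0\to\hl^{n+1}$. Its $0$-th component is $T$, and
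$[\mathbf T\xi,\mathbf T\xi]=2\gamma\|\xi\|^2$. In particular, $T^{-1}$ is bounded.
Let $\zeta\in\hl^{n+1}$ satisfy $[\zeta,\zeta]=0$, and put $\xi=T^{-1}\zeta_0$.
The $0$-th component of $\zeta-\mathbf T\xi$ vanishes, and so
\begin{equation}\label{eq:null}
0\geq[\zeta-\mathbf T\xi,\zeta-\mathbf T\xi]
=2\gamma\|\xi\|^2-2\re[\zeta,\mathbf T\xi].
\end{equation}
Suppose that $(z,z_1)$ and $(z,z_2)$ are good, and take $\zeta=Z(z)\eta$. By
\eqref{eq:twopoint} and \eqref{eq:null}, one has
$\|T^{-1}Z_0(z)\eta\|\le C\|\eta\|$. Hence $\D_0\subset\dom Z_0(z)$, and
$Z_0(z)T^{-1}$ is bounded.

Now choose distinct $z_1,\dots,z_{n+1}$ such that the $\hat z_j$ form a basis, all
pairs $(z_j,z_l)$ are good, and $(z,z_j)$ is good for a.e.\ $z$. Then
$\D_0\subset\D$. For the converse, let $\xi\in\D$ and apply the previous paragraph
to a generic pair $(z,z')$ in place of $(z_1,z_2)$. This gives
$\xi\in\dom Z_0(z)\cap\dom Z_0(z')\subset\D_0$. Define $Q$ on $\D$ by
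$Q\hat z_j=Z(z_j)$. Then \eqref{eq:lorentz} holds by linearity. For a.e.\ $z$ and
every $\xi\in\D$, the vector $\zeta=Z(z)\xi-(Q\hat z)\xi$ satisfies
$[\zeta,\zeta]=0$ and $[\zeta,\mathbf T\D]=0$, by \eqref{eq:twopoint}. Thus
\eqref{eq:null} gives $\zeta_0=0$, and hence $\zeta=0$.
\end{proof}

\section{The Gaussian Deformation}\label{sec:deform}
Let $\G$ and $\La$ be as in Theorem \ref{thm:A}. Exchanging them if necessary, we
assume $m\le n$, and we put $d=n-1$. We write
\[
M=\M_k\otimes L(\G)\quad\mbox{and}\quad L(\La)=pMp,
\]
and denote by $\tau$ the tracial state of $M$. Expand $v_s=\sum_gx_{s,g}u_g$ with
$x_{s,g}\in\M_k$, and put $P(s,g)=\|x_{s,g}\|_2^2$. By the inequality of Bessel,
\begin{equation}\label{eq:stoch}
\sum_gP(s,g)\le1\quad\mbox{and}\quad\sum_sP(s,g)\le k^2.
\end{equation}
Put $\psi_l(s)=\sum_gP(s,g)e^{-l|g|}$. By \eqref{eq:stoch} and Jensen's inequality,
$\psi_l\in\ell^q(\La)$ whenever $q\geq1$ and $ql>m-1$.

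For a unitary representation $(\sigma,\hv_\sigma)$ of $\G$, let $\hh(\sigma)$ be
the $M$-$M$ bimodule $\hv_\sigma\otimes L^2(M)$, where the left action is given by
$\Phi(au_g)=\sigma(g)\otimes au_g$ and the right action is on the second leg. We
take $(\pi,\hv,b)$ from Section \ref{sec:lattice} for $\SO^\circ(m,1)$, and put
$\hh_l=\hh(\pi^{\otimes l})$. For any bimodule $\hh$, the group $\La$ acts on
$p\hh p$ by conjugation. We say $\hh$ is \emph{small} if this representation is.

Let $\xi\in\hv^{\otimes l}$ be a tensor product of spherical harmonics, $a\in\M_k$,
$h\in\G$ and $\eta=p(\xi\otimes au_h)p$. By Lemma \ref{lem:cocycle}, one has
\begin{equation}\label{eq:coef}
|\ip{v_s\eta v_s^*,\eta}|
=\Bigl|\sum_g\ip{\pi^{\otimes l}(g)\xi,\xi}\ip{x_{s,g}a,ax_{s,h^{-1}gh}}\Bigr|
\le C_\eta\psi_l(s).
\end{equation}
Such vectors are total in $p\hh_lp$. Fix a free ultrafilter $\omega$ on $\N$. An
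ultrapower of a representation is weakly contained in that representation. Hence
Lemma \ref{lem:small} and \eqref{eq:coef} imply that
\begin{equation}\label{eq:easy}
\Bigl(\bigoplus_{l\geq2}\hh_l\Bigr)^\omega\quad\mbox{and}\quad
\bigl(L^2(pMp)\ominus\C p\bigr)^\omega\quad\mbox{are small.}
\end{equation}
For the second space, we used that $\La$ has amenable centralizers, so that its
conjugation representation on $\ell^2(\La\setminus\{1\})$ is weakly contained in the
regular one.

Let $\G\curvearrowright\Omega$ be the Gaussian action associated with the real part
of $\pi$, and denote by $\omega_\xi$ the Gaussian variable of a real vector $\xi$.
Put $\tilde M=\M_k\otimes(L^\infty(\Omega)\rtimes\G)$. Then $L^2(\tilde M)$ is the
direct sum of $L^2(M)$, $\hh_1$ and a sub-bimodule of $\bigoplus_{l\geq2}\hh_l$,
and $\hh_1$ is stable under the adjoint. We define automorphisms $\alpha_t$ of
$\tilde M$, trivial on $\M_k\otimes L^\infty(\Omega)$, by
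$\alpha_t(u_g)=\exp(it\omega_{b(g)})u_g$. Let $\beta$ be the automorphism which
fixes $M$ and sends $\omega_\xi$ to $-\omega_\xi$. One has
$\beta\alpha_t=\alpha_{-t}\beta$ and $\lim_{t\to0}\|\alpha_t(x)-x\|_2=0$. See
\cite{ps} for this construction.

The actions of $M$ on a Hilbert space ultrapower need not be normal. The next lemma
has to take care of the singular parts.

\begin{lem}\label{lem:ess}
The bimodule $\hh_1^\omega\ominus\hh_1$ is small.
\end{lem}
\begin{proof}
We split both actions of $M$ into their normal and singular parts. This
decomposes $\hh_1^\omega\ominus\hh_1$ into three sub-bimodules: one on which the
right action is singular, one on which the left action is singular, and one,
$\hh_{\mathrm{nor}}$, on which both are normal.

Let $\eta=(\eta_j)\in p\hh_1^\omega p$ be singular for the right action. We view
$\eta_j$ as a column in $L^2(\B(\C\oplus\hv)\vt M)$. Then
$|\eta_j|\in L^2(pMp)$ defines the same functional on $M$ as $\eta_j$ does for the
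right action. Thus $(|\eta_j|)$ is a singular vector, and is orthogonal to the
normal vector $p$. Also, $|\eta_j^*|$ belongs to the bimodule $L^2(\B(\hv)\vt M)$,
on which $M$ acts on both sides through $\Phi$. This bimodule is isomorphic to
$\hh(\pi\otimes\bar\pi)\cong\hh_2$, by
$\xi\otimes\bar\zeta\otimes au_h\mapsto\xi\otimes\overline{\pi(h)\zeta}\otimes au_h$.
By \eqref{eq:easy}, both $(|\eta_j|)$ and $(|\eta_j^*|)$ have small coefficients.
So does $\eta$, by Lemma \ref{lem:cs} with $x=\Phi(v_s)$ and $y=v_s$. Vectors which
are singular for the left action are dealt with by taking adjoints.

We treat $\hh_{\mathrm{nor}}$ by the Akemann--Ostrand argument, as in
\cite{ozawa}. The space $\hh_1^\omega\ominus\hh_1$ is the direct sum of
$(\hv^\omega\ominus\hv)\otimes L^2(M)$ and the space of sequences whose component
at every $h\in\G$ tends to zero. Both are invariant under the two actions of
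$A=\M_k\otimes C^*_r(\G)$. Each carries a unital representation of $C(S)$ which is
covariant for the left action and commutes with the right one. On the first, it is
given by Lemma \ref{lem:cocycle}(3). On the second, $f$ multiplies the component at
$h$ by $\tilde f(ho)$, where $\tilde f$ is any continuous extension of $f$ to the
closed ball. Since $C(S)\rtimes\G$ is nuclear, the representation of
$A\otimes A^{\mathrm{op}}$ is continuous for the minimal tensor norm. The complete
metric approximation property gives complete contractions $m_i\colon M\to A$ such
that $m_i(x)\to x$ $*$-strongly for all $x\in M$. Applying $m_i\otimes m_i$ and using
normality, we see that the representation of $M\otimes M^{\mathrm{op}}$ on
$\hh_{\mathrm{nor}}$ is continuous for the minimal tensor norm too. Hence the
representation of $\La$ on $p\hh_{\mathrm{nor}}p$ is weakly contained in
$s\mapsto v_s\otimes\bar v_s$, which is a multiple of the regular representation.
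Now Lemma \ref{lem:small} applies.
\end{proof}

\begin{prop}\label{prop:harmonic}
One has $\bar H^1(\La,p\hh_1p)\neq0$.
\end{prop}
\begin{proof}
Write $\alpha_j$ for $\alpha_{1/j}$, and let $\rho_j$ be the representation of $\La$
on $\alpha_j(p)L^2(\tilde M)p$ given by $\rho_j(s)\eta=\alpha_j(v_s)\eta v_s^*$. It
commutes with the anti-unitary operator $J_j\eta=\alpha_j\beta(\eta^*)$.

We claim that $\rho_j$ has no non-zero invariant vector. Otherwise, there is a
non-zero $\eta$ such that $\alpha_j(x)\eta=\eta x$ for all $x\in pMp$. Since $M$ is a
factor, there is also one which satisfies this for all $x\in M$. But the
representation $\eta\mapsto\alpha_j(u_g)\eta u_g^*$ of $\G$ is mixing. Indeed, its
coefficient between $a\exp(i\omega_\xi)u_h$ and $a'\exp(i\omega_{\xi'})u_{h'}$ is
bounded by $C\exp(-\frac12\|j^{-1}b(g)+\pi(g)\xi-\xi'\|^2)$, and $b$ is proper.

Let $\rho=\prod_\omega\rho_j$. We claim next that
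\begin{equation}\label{eq:split}
\rho=\C p\oplus p\hh_1p\oplus(\mbox{a small representation}).
\end{equation}
By \eqref{eq:easy} and Lemma \ref{lem:ess}, this is true for the conjugation
representation on $pL^2(\tilde M)^\omega p$. Let
$L^2(\tilde M^\omega)\subset L^2(\tilde M)^\omega$ be the closure of the
operator-norm bounded sequences. Its orthogonal complement $\mathcal S$ consists of
the sequences $(\eta_j)$ such that $\lim_\omega\|\eta_j\|_1=0$. The representation
$\rho$ respects this decomposition. On $pL^2(\tilde M^\omega)p$ it coincides with
conjugation, because $\|\alpha_j(v_s)-v_s\|_2\to0$. If $\eta=(\eta_j)\in\mathcal S$ is
a vector of $\rho$, then $(|\eta_j|)$ and $(\alpha_j^{-1}(|\eta_j^*|))$ belong to
$p\mathcal Sp$. They are orthogonal to $L^2(\tilde M)$, so they have small
coefficients for conjugation. By Lemma \ref{lem:cs}, the coefficient
$\ip{\rho(\cdot)\eta,\eta}$ is small. This proves \eqref{eq:split}.

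We now construct a harmonic cocycle by the usual rescaling argument (cf.\
\cite{shalom2}). Let $\mu$ be a finitely supported generating symmetric probability
measure on $\La$. Put $L_j=1-\rho_j(\mu)$ and $\zeta_j=\alpha_j(p)p$. Then
$\e_j=\ip{L_j\zeta_j,\zeta_j}^{1/2}\to0$. The vector
$\xi_j=\chi_{[0,\e_j]}(L_j)\zeta_j$ is fixed by $J_j$, and
$\|\xi_j-\zeta_j\|^2\le\e_j$. Thus $\xi_j\to p$, and
$r_j=\ip{L_j\xi_j,\xi_j}^{1/2}$ is non-zero for large $j$ by the first claim. Define
a cocycle for $\rho$ by
\[
c(s)=\bigl(r_j^{-1}(\rho_j(s)\xi_j-\xi_j)\bigr)_j.
\]
One has $\sum_s\mu(s)\|c(s)\|^2=2$. Since $\|L_j\xi_j\|\le\e_j^{1/2}r_j$, the cocycle
$c$ is $\mu$-harmonic. As $J_j\xi_j=\xi_j$, the number $\ip{\rho_j(s)\xi_j,\xi_j}$ is
real. Hence
\[
\ip{\rho_j(s)\xi_j-\xi_j,\xi_j}=-\tfrac12\|\rho_j(s)\xi_j-\xi_j\|^2=O(r_j^2),
\]
and so $c(s)$ is orthogonal to $p$. The component of $c$ in the small summand of
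\eqref{eq:split} is harmonic, and vanishes by Proposition \ref{prop:coh}. Therefore,
$c$ is a non-zero harmonic cocycle with values in $p\hh_1p$.
\end{proof}

It follows that the two length functions agree, up to a bounded error, on a set of
positive density.

\begin{cor}\label{cor:overlap}
One has $m=n$, and
\[
\liminf_{\e\to0^+}\ \e\sum_{s,g}P(s,g)e^{-(d+\e)(|s|+|g|)/2}>0.
\]
\end{cor}
\begin{proof}
By Propositions \ref{prop:coh} and \ref{prop:harmonic} and by \eqref{eq:coef},
\[
\liminf_{\e\to0^+}\ \e\sum_{s,g}P(s,g)e^{-(d-1+\e)|s|-|g|}>0.
\]
If $m<n$, then $\psi_1\in\ell^q(\La)$ for some $q<d$. It is small by H\"older's
inequality, which is a contradiction. So $m=n$. By \eqref{eq:stoch}, the terms with
$|g|\geq|s|+R$ contribute at most $e^{-R}\e\sum_se^{-(d+\e)|s|}\le Ce^{-R}$, and those
with $|s|\geq|g|+R$ contribute at most
$k^2e^{-R}\e\sum_ge^{-(d+\e)|g|}\le Ce^{-R}$. Fix $R$ so large that the remaining
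terms have a positive lower limit. On these terms, the two weights are comparable
uniformly in $0<\e<1$.
\end{proof}

\section{Proof of Theorem \ref{thm:B}}\label{sec:B}
We keep the notation, and put $\BB=\M_k\otimes\BB(\G)$. Let $\p$ be the state on $\BB$
obtained from $dy$ and $\tau$, and let $\xi=\p^{1/2}$ be its vector in the positive
cone of $L^2(\BB)$. It commutes with $\M_k\otimes L^\infty(S)$, and
\begin{equation}\label{eq:RN}
u_g\xi u_g^*=j_g^{d/2}\xi,\quad\mbox{where }j_g=(g^{-1})'.
\end{equation}
Hence $f\otimes x\mapsto f\xi x$ identifies $\hh(\sigma_0)$ with the $M$-$M$ bimodule
$L^2(\BB)$. By Lemma \ref{lem:irred}, this bimodule is irreducible, and so $\BB$ is a
factor. Likewise, $L^2(p\BB p)$ and $L^2(\BB(\La))$ are irreducible
$L(\La)$-$L(\La)$ bimodules.

\begin{proof}[Proof of Theorem \ref{thm:B}]
We realize both standard forms by a Patterson--Sullivan construction. Let $\mathfrak S$
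be the space of Hilbert--Schmidt operators on $L^2(M)$. It is a bimodule, for
composition with the left action of $M$. Let $T_j\in\mathfrak S$ be the unit vector
which acts on each subspace $\M_ku_g$ as the scalar $c_je^{-(d+1/j)|g|/2}$. By the
counting estimate, $c_j^2\geq c/j$. For $f\in C(S)$, choose a continuous extension
to the closed ball, and let $\tilde f$ act on $\M_ku_g$ as its value at $go$. We
define
\[
V_\G\colon L^2(\BB)\to\mathfrak S^\omega,\qquad V_\G(f\xi x)=(\tilde fT_jx)_j
\quad(f\in C(S),\ x\in M).
\]
If a trace class operator $R$ is scalar on each $\M_ku_g$, then
$\Tr(Rx)=\Tr(R)\tau(x)$ for $x\in M$. Since the Patterson--Sullivan measures converge
to $dy$, it follows that $V_\G$ is a well-defined isometry. It is right $M$-linear.
One has $e^{|h|-|g^{-1}h|}\to j_g(y)$ as $ho\to y$, and hence
$\|u_gT_ju_g^*-\tilde j_g^{\,d/2}T_j\|_{\mathfrak S}\to0$. By \eqref{eq:RN}, we get
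\[
V_\G(a\xi a')=(\tilde aT_j\tilde a')_j
\]
for $a,a'$ in the algebraic crossed product $\M_k\otimes(C(S)\rtimes_{\mathrm{alg}}\G)$,
where $\tilde a$ is obtained from $a$ by replacing each $f$ with $\tilde f$. Since
$\|x\tilde fT_jx'\|_{\mathfrak S}\le\|x\|_2\|\tilde f\|\|x'\|$, the left action of $M$ on
the range is normal. Thus $V_\G$ is $M$-bimodular. The positive cone of $L^2(\BB)$ is
the closure of the vectors $a\xi a^*$, so $V_\G$ maps it into the closure of the set of
sequences of positive operators.

The same construction for $\La$ gives an $L(\La)$-bimodular isometry $V_\La$ from
$L^2(\BB(\La))$ into $\mathfrak S^\omega$, with the same positivity property. Here we
extend operators on $L^2(pMp)$ by zero. Let $\xi'$, $T_j'$ and $c_j'$ be the
corresponding objects. Then,
\[
U=V_\La^*V_\G\colon L^2(p\BB p)\to L^2(\BB(\La))
\]
is $L(\La)$-bimodular. The cones are self-dual, and the trace of a product of two
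positive operators is non-negative. So both $U$ and $U^*$ preserve the cones. By
Corollary \ref{cor:overlap},
\[
\ip{U(p\xi p),\xi'}=\lim_\omega\Tr(T_jT_j')
=\lim_\omega\frac{c_jc_j'}{\tau(p)}\sum_{s,g}P(s,g)e^{-(d+1/j)(|s|+|g|)/2}>0.
\]
By irreducibility, we may rescale $U$ to be a unitary operator which maps one cone
onto the other. By Connes' theorem (\cite{connes:cone}, see \cite[Theorem 3.2.15]{br}),
there is a Jordan isomorphism $\alpha\colon p\BB p\to\BB(\La)$ such that
$\ip{\alpha(x)U\zeta,U\zeta}=\ip{x\zeta,\zeta}$ for all $\zeta$ in the cone. Since $U$
is bimodular, $\alpha$ is the identity on $L(\La)$. A Jordan isomorphism between
factors is an isomorphism or an anti-isomorphism, and $L(\La)$ is not commutative.
Hence $\alpha$ is a $*$-isomorphism. This completes the proof.
\end{proof}

\section{Proof of Theorems \ref{thm:A} and \ref{thm:C}}\label{sec:C}
Now let $n\geq2$ and suppose that $\BB(\La)=p\BB p$, compatibly with $L(\La)=pMp$. We
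identify $\BB(\G)$ with $p_0\BB p_0$, where $p_0\in\M_k$ is a minimal projection. We
write $y$ for the coordinate on the boundary of $\G$, and $z$ for that on the boundary
of $\La$. Let $\p_\G$ and $\p_\La$ be the canonical positive functionals on the two
corners, scaled to agree with $\tau$ on $L(\G)$ and $L(\La)$. Let $\xi_\G$ and $\xi_\La$
be their square roots. Put
\[
\hl=p_0L^2(M)p\quad\mbox{and}\quad\hk=p_0L^2(\BB)p.
\]
There are two identifications of $L^2(S)\otimes\hl$ with $\hk$, namely
$f\otimes x\mapsto f(y)\xi_\G x$ and $f\otimes x\mapsto x\xi_\La f(z)$. We call them the
\emph{$\G$-picture} and the \emph{$\La$-picture}. Functions of $y$ act on $\hk$ from the
left, and functions of $z$ act from the right. Let $D$ be the $d$-th root of the
relative modular operator on $\hk$, i.e.,
$D^w\zeta=\p_\G^{w/d}\zeta\p_\La^{-w/d}$ for $w\in i\R$. It is positive and injective,
and commutes with the functions of $y$ and of $z$. One has
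\begin{equation}\label{eq:modular}
D^{d/2}(x\xi_\La)=\xi_\G x\quad(x\in\hl).
\end{equation}
Define operators on $\hk$ by
\[
Z_i=D^{-1}\hat y_i\quad\mbox{and}\quad Z_i'=D\hat z_i\quad(0\le i\le n).
\]
In the $\La$-picture, $D$ and $y_i$ are decomposable, and we obtain fields $Z_i(z)$ as
in Section \ref{sec:misc}. In the $\G$-picture, we obtain fields $Z_i'(y)$. Exchanging
$\G$ and $\La$ exchanges $Z$ and $Z'$.

For $g\in\G$, $s\in\La$ and $w\in i\R$, let $L_w(g)$ be left multiplication by
$j_g^wu_g$, and let $R_w(s)$ be right multiplication by $v_s(s')^w$. Let $r_s$ be right
multiplication by $v_s$ on $\hl$. By \eqref{eq:RN}, one has
$L_w(g)=\sigma_w(g)\otimes u_g$ in the $\G$-picture and
$R_w(s)=\sigma_w(s^{-1})\otimes r_s$ in the $\La$-picture. Moreover,
\begin{equation}\label{eq:shift}
D^wL_{w'}(g)=L_{w'-w}(g)D^w\quad\mbox{and}\quad D^wR_{w'}(s)=R_{w'+w}(s)D^w.
\end{equation}
Let $I_w^\G$ and $I_w^\La$ be the operator $I_w\otimes1$ in the respective pictures.

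\begin{lem}\label{lem:KS}
There is a nowhere vanishing continuous function $c(w)$ on $\re w\geq0$, holomorphic in
the interior and positive on $[0,\infty)$, such that
\begin{equation}\label{eq:KS}
\ip{I_w^\G\zeta,\zeta'}=c(w)\ip{I_w^\La D^w\zeta,D^{\bar w}\zeta'}
\end{equation}
for all $\zeta,\zeta'$ in $\hk_0=\bigcup_j\chi_{[1/j,j]}(D)\hk$. The fields $Z$ and $Z'$
satisfy the hypothesis of Lemma \ref{lem:linear}.
\end{lem}
\begin{proof}
Let $w\in i\R$. The operator $I^\G_w$ intertwines $L_w$ with $L_{-w}$ and commutes with
$R_0$. The operator $I_w^\La$ intertwines $R_w$ with $R_{-w}$ and commutes with $L_0$. By
\eqref{eq:shift}, the unitary operator $D^wI_w^\La D^w$ has the same two properties as
$I_w^\G$. By Lemma \ref{lem:irred}, they are proportional.

Consider the two sesquilinear forms on $\hk_0$ which appear in \eqref{eq:KS}. They are
continuous for $\re w\geq0$, holomorphic in the interior, and non-zero for every $w$.
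Their $2\times2$ minors vanish on $i\R$, and hence everywhere. This defines $c(w)$. For
real $w$ both forms are Hermitian, so $c(w)$ is real. It is positive because $c(0)=1$.

By \eqref{eq:kernels}, one has
$I^\G_{d/2+1}=\sum_i\iota_i\,\hat y_iI^\G_{d/2}\hat y_i$. Evaluate both sides at
$D^{-d/2-1}\zeta$ and $D^{-d/2-1}\zeta'$, and use \eqref{eq:KS}. We get
\[
c(d/2+1)\ip{I^\La_{d/2+1}\zeta,\zeta'}
=c(d/2)\sum_i\iota_i\ip{I^\La_{d/2}Z_i\zeta,Z_i\zeta'}.
\]
With $\kappa=c(d/2+1)/c(d/2)$, this reads in the $\La$-picture as
\[
\iint\kappa[\hat z,\hat z']\ip{\zeta(z),\zeta'(z')}\,dz\,dz'
=\iint[Z(z)\zeta(z),Z(z')\zeta'(z')]\,dz\,dz'.
\]
Take $\zeta(z)=f(z)\chi_{[1/j,j]}(D(z))\xi$, with $f\in L^\infty(S)$ and $\xi$ in a
countable dense subset of $\hl$, and likewise for $\zeta'$. This gives
\eqref{eq:twopoint} for a.e.\ $(z,z')$ on cores, and hence on the whole domains. The
assertion for $Z'$ follows by symmetry.
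\end{proof}

Let $(Q,\D,T)$ and $(Q',\D')$ be given by Lemma \ref{lem:linear} for $Z$ and $Z'$,
respectively.

\begin{lem}\label{lem:transpose}
One has $\D\subset\D'$, and $Q'_{ji}=c(d/2+1)^{-1}\iota_i\iota_jQ_{ij}$ on $\D$.
\end{lem}
\begin{proof}
Let $\xi,\eta\in\D$. Put $\zeta=\hat y_i\xi_\G\xi$ and $\zeta'=\eta\xi_\La\hat z_j$, and
let $\nu$ be the spectral measure of $D$ on $(0,\infty)$ with respect to $\zeta$ and
$\zeta'$. Write $\hat\nu(w)=\int r^wd\nu(r)$. Let $l(0)=0$ and $l(i)=1$ for $i\geq1$.
For $w\in i\R$, one has $D^{-w}I_w^\G=c(w)I_w^\La D^w$, and hence
\begin{equation}\label{eq:functional}
\mu_{l(i)}(w)\,\hat\nu(-w)=c(w)\,\mu_{l(j)}(w)\,\hat\nu(w).
\end{equation}
First take $i=j=0$ and $\eta=\xi$, and put $a=d/2+2$. By \eqref{eq:modular}, the measure
$\nu$ is positive, $\hat\nu(d/2)=\|\xi\|^2$, and
$\hat\nu(-a)=\int\|Z_0(z)\xi\|^2dz<\infty$. Thus \eqref{eq:functional} extends $\hat\nu$
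holomorphically to $0<\re w<a$, and continuously to the closure. By Landau's theorem,
the Laplace transform of a positive measure is singular at its abscissa of convergence.
So the integral $\hat\nu(w)$ converges for $0\le w<a$, and at $w=a$ by monotone
convergence. Since $\hat\nu(a)=\int\|Z_0'(y)\xi\|^2dy$, we get $\xi\in\D'$.

Now let $i,j,\xi,\eta$ be arbitrary. By \eqref{eq:modular}, the vectors
$D^{-d/2-1}\zeta$, $D\zeta$ and $D^{d/2}\zeta'$ are defined. So $\hat\nu(w)$ converges
absolutely for $|\re w|\le d/2+1$, and \eqref{eq:functional} holds at $w=d/2+1$. Put
$\gamma_i=\int\hat y_i^2dy$. At this point $w$, one has $\mu_{l(i)}(w)=\iota_i\gamma_i$,
and
\begin{align*}
\hat\nu(-w)&=\int\ip{Z_i(z)\xi,\eta}\hat z_j\,dz=\gamma_j\ip{Q_{ij}\xi,\eta},\\
\hat\nu(w)&=\int\ip{Z_j'(y)\xi,\eta}\hat y_i\,dy=\gamma_i\ip{Q'_{ji}\xi,\eta}.
\end{align*}
The assertion follows.
\end{proof}

\begin{lem}\label{lem:commute}
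The operators $Q_{ij}$ are essentially self-adjoint, and their closures commute strongly.
\end{lem}
\begin{proof}
Fix $\xi,\eta\in\D$ and put
$C_{ij,kl}=\ip{Q_{kl}\xi,Q_{ij}\eta}-\ip{Q_{ij}\xi,Q_{kl}\eta}$, so that
$C_{ij,kl}=-C_{kl,ij}$. Since $Z_i(z)$ and $Z_k(z)$ commute, the quadratic form
$a\mapsto\sum_{j,l}C_{ij,kl}a_ja_l$ vanishes on the light cone. Hence it is a multiple of
$[a,a]$. Its trace $\sum_j\iota_jC_{ij,kj}$ is zero, by \eqref{eq:lorentz} for $Q'$ and
Lemma \ref{lem:transpose}. So the form vanishes, i.e., $C_{ij,kl}=-C_{il,kj}$. The same
argument with $Q$ and $Q'$ exchanged gives $C_{ij,kl}=-C_{kj,il}$. Therefore,
\[
C_{ij,kl}=-C_{il,kj}=C_{kj,il}=-C_{ij,kl},
\]
and all $C_{ij,kl}$ vanish. Recall that $T$ is a real linear combination of the $Q_{ij}$,
and that $\D=T^{-1}\hl$. The identities just proved show that the bounded operators
$Q_{ij}T^{-1}$ are self-adjoint and commute with each other. They commute with $T^{-1}$
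because the $Q_{ij}$ are symmetric. Now the spectral theorem applies.
\end{proof}

We are now ready to recover the isometry.

\begin{proof}[Proof of Theorem \ref{thm:C}]
By Lemma \ref{lem:commute}, the matrix $\kappa^{-1/2}Q$ has a joint spectral measure $E$
on $\hl$. For a.e.\ $z$, the self-adjoint operator $Z_i(z)$ is the closure of
$\sum_jQ_{ij}\hat z_j$. By \eqref{eq:lorentz} and the positivity of $Z_0(z)$, the measure
$E$ is supported on the group $\tilde G=\Isom(\Hy^n)$ of Lorentz matrices which preserve
the forward cone. By \eqref{eq:shift} and \eqref{eq:cone}, one has
$L_0(g)ZL_0(g)^*=g^{-1}Z$ and $R_0(s)ZR_0(s)^*=s'(z)Z$. In the $\La$-picture, these say
that $u_gZ(z)u_g^*=g^{-1}Z(z)$ and $r_sZ(sz)r_s^*=s'(z)Z(z)$. Thus $u_gQu_g^*=g^{-1}Q$ and
$r_sQr_s^*=Qs^{-1}$. Equivalently, for Borel subsets $\Sigma\subset\tilde G$,
\[
u_gE(\Sigma)u_g^*=E(g\Sigma)\quad\mbox{and}\quad r_sE(\Sigma)r_s^*=E(\Sigma s).
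\]
The projections $E(\Sigma)$ with $\Sigma\La=\Sigma$ commute with all $r_s$. So they
generate an abelian subalgebra $A$ of $L(\G)$, which is normalized by $\G$. The lattice
$\G$ has the property \HH$^+$ by \cite[Theorem 2.3]{op2}. Hence, by Theorems 3.1 and A in
\cite{op2}, the regular amenable subalgebra $A$ has a minimal projection. This projection
has finitely many $\G$-conjugates, and so it equals $1$ by the ICC property. It follows
that $E$ is concentrated on a single coset $h\La$, and that $\G h\subset h\La$.

Let $x$ be a unit vector in the range of $E(\{h\})$. The vectors $xv_s$, $s\in\La$, are
mutually orthogonal, and so are the vectors $u_gx$, $g\in\G$. Hence $x^*x$ is a multiple
of $p$, and $xx^*$ is a multiple of $p_0$. Thus $x$ is a multiple of a partial isometry
from $p$ onto $p_0$, which proves $t=1$. Moreover, the vectors $xv_s$ span $\hl$. So each
$E(\{hs\})$ is the rank one projection onto $\C xv_s$. Therefore,
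$u_gx\in{\mathbb T}\,xv_{h^{-1}gh}$ for all $g\in\G$. As the vectors $u_gx$ also span
$\hl$, one has $h^{-1}\G h=\La$. The scalars which occur form a character. This completes
the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A} and Corollary \ref{cor:A}]
The theorem follows from Theorems \ref{thm:B} and \ref{thm:C}. It implies the first two
assertions of the corollary. Let $\G=\pi_1X$, and recall that $\Isom(X)$ is the normalizer
of $\G$ in $\Isom(\Hy^n)$ modulo $\G$. By the theorem, the natural homomorphism from
$\Hom(\G,{\mathbb T})\rtimes\Isom(X)$ into $\Out(L(\G))$ is surjective. Suppose that
$wu_gw^*=\chi(g)u_{hgh^{-1}}$ for all $g\in\G$. Then, the modulus of the Fourier
coefficients of $w$ is invariant under the maps $a\mapsto hgh^{-1}ag^{-1}$. If $a\in\G$
has a finite orbit, then $h^{-1}a$ centralizes a finite index subgroup of $\G$, and so
$a=h$. Hence $h\in\G$, $w\in{\mathbb T}u_h$ and $\chi=1$.
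\end{proof}

\end{document}
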